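\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\title{On pluricanonical separation of points on minimal 3-folds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\caG}{{\mathcal G}}
\newcommand{\roundup}[1]{\lceil{#1}\rceil}
\newcommand{\rounddown}[1]{\lfloor{#1}\rfloor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
Let $X$ be a minimal 3-fold of general type, and let $U_X$ be the set of its nonsingular points through which only subvarieties of general type pass. We prove that $|mK_X|$ separates any $n\geq 2$ points of $U_X$ once $m>6n+8\sqrt n+8\sqrt[3]{n}$. The coefficient $6$ cannot be lowered below $5$. In particular, the $m$-th canonical map is injective on $U_X$ for all $m\geq 34$. The main step is that every curve meeting $U_X$ has canonical degree at least $1/6$.
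\end{abstract}
\maketitle

\section{\bf Introduction}

A basic problem about varieties of general type is to find how large the weight of pluricanonical forms must be for them to tell points apart. We study this problem for complex projective 3-folds.

Let $X$ be a minimal 3-fold of general type, so that $X$ is $\bQ$-factorial and terminal and $K_X$ is nef and big. Write $\varphi_m$ for the map given by $|mK_X|$. The {\it canonical stability index} $r_s(X)$ is the least $m$ such that $\varphi_l$ is birational for every $l\geq m$, and $r_3$ is the supremum of $r_s(X)$ over all $X$. The following is known:
\begin{itemize}
\item[$\diamond$] $r_3$ is finite, by Hacon--McKernan \cite{HM}, Takayama \cite{Tak06} and Tsuji.
\item[$\diamond$] $r_3\geq 27$, because of Iano-Fletcher's hypersurface $X_{46}\subset\bP(4,5,6,7,23)$ \cite{IF}. Whether equality holds is asked in \cite[Question 1.6]{HM}.
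\item[$\diamond$] $r_3\leq 61$, by Chen--Chen \cite{EXPIII}.
\item[$\diamond$] $r_3\leq 57$, by M. Chen \cite{Chen18}, who proved $r_s(X)\leq 57$ when the pluricanonical section index $\delta(X)=\min\{m\mid P_m(X)\geq 2\}$ equals $18$.
\item[$\diamond$] $\varphi_m$ is generically finite for $m\geq 38$, by Zhang \cite{Zhang}.
\end{itemize}
Recently Bie--Du--Yu \cite{BDY} proved the sharp inequality $K_X^3\geq\frac1{420}$. Since $\delta(X)=18$ forces $K_X^3=\frac1{1170}$, that case does not occur.

Birationality says that two points can be separated on some unspecified open set. We strengthen the conclusion of \cite{Chen18} in two ways: we separate any number of points, and we say where this can be done. Put
$$U_X=\left\{x\in X_{\rm reg}\ \middle|\ \begin{array}{l}\text{every irreducible curve or surface}\\ \text{through $x$ is of general type}\end{array}\right\}.$$
This set contains the very general points of $X$. We say that $|mK_X|$ {\it separates} a finite set $\Sigma\subset U_X$ if the evaluation map from $H^0(X,mK_X)$ to the sum of the fibers at the points of $\Sigma$ is surjective. Our main result is the following.

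\begin{thm}\label{main} Let $X$ be a minimal 3-fold of general type and let $n\geq 2$. Then $|mK_X|$ separates any $n$ distinct points of $U_X$ whenever
$$m>6n+8\sqrt n+8\sqrt[3]{n}.$$
\end{thm}

The points are not assumed to be in general position relative to each other.

\begin{cor}\label{cc} The map $\varphi_m$ is defined and injective on $U_X$ for all $m\geq 34$, and hence $r_3\leq 34$. For all $m\geq 53$, the system $|mK_X|$ separates any four points of $U_X$.
\end{cor}

By multiplying sections, a universal birationality bound $m_0$ yields the separation of $n$ points of some open set for $m\geq (n-1)m_0$. As $m_0\geq 27$, this cannot give the growth in Theorem \ref{main}. In fact we determine the growth exactly for each $X$. Let $r_s(X;n)$ be the least $m$ such that $|lK_X|$ separates any $n$ distinct points of $U_X$ for every $l\geq m$, and put
$$\xi(X)=\inf\{(K_X\cdot C)\mid C \text{ is an irreducible curve meeting } U_X\}.$$

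\begin{thm}\label{slope} Let $X$ be a minimal 3-fold of general type. Then $\xi(X)\geq\frac16$ and, for all $n\geq 2$,
$$\frac n{\xi(X)}\leq r_s(X;n)\leq \frac n{\xi(X)}+27\sqrt n+2.$$
A general $X_{46}$ has $\xi\leq\frac15$. Thus the coefficient $6$ in Theorem \ref{main} cannot be replaced by a number smaller than $5$.
\end{thm}

We do not decide whether $r_3=27$, nor whether the best coefficient is $5$.

The points are separated by cutting down log canonical centers, following Angehrn--Siu \cite{AS}, Helmke \cite{Hel} and Kawamata \cite{Ka97}. This method was applied to pluricanonical maps in \cite{HM,Tak06}, and to 3-folds of large volume by Todorov \cite{Tod}. The new ingredient is Theorem \ref{curve}, which bounds $K_X^3$ from above in terms of the degree of a single curve. Its closest predecessors are the estimates in \cite[Section 3]{EXPIII} for curves cut out by pluricanonical systems. Its proof also uses differentiation in a parameter, an idea of Ein--K\"uchle--Lazarsfeld \cite{EKL}. The constants above depend on the computer-assisted theorem of \cite{BDY}. Remark \ref{without} records what we get without it.
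\bigskip

The following notation is used:
\begin{itemize}
\item[$\diamond$] ``$\sim_\bQ$'' stands for $\bQ$-linear equivalence and ``$\equiv$'' for numerical equivalence;
\item[$\diamond$] $\{a\}=a-\rounddown{a}$ for a real number $a$;
\item[$\diamond$] ``lc'' means log canonical.
\end{itemize}

\section{\bf Preliminaries}

\subsection{Convention}\label{conv} A variety is of general type if a resolution of it is. The genus of a curve is its geometric genus.
\begin{itemize}
\item[(1)] The curves and surfaces on $X$ which are not of general type fall into countably many families, none of which covers $X$. A degeneration of such a variety has no component of general type, by the lower semicontinuity of plurigenera \cite{Tak07}. So $X\setminus U_X$ is a countable union of proper closed subsets.
\item[(2)] The exceptional locus of the morphism from $X$ to its canonical model is covered by rational curves \cite{Ka91}. So this morphism is an isomorphism near each point of $U_X$.
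\item[(3)] Let $v$ be a monomial valuation with positive rational weights $(1,a,b)$ at a nonsingular point of $X$. The condition $v\geq w$ has codimension asymptotic to $w^3/(6ab)$. Hence, for each $w<(abK_X^3)^{1/3}$, there is an effective $D\sim_\bQ K_X$ with $v(D)>w$.
\end{itemize}

\subsection{Some frequently used results}

\begin{thm}\label{vol} Let $X$ be a minimal 3-fold of general type.
\begin{itemize}
\item[(1)] {\rm (\cite[Theorem 1.1]{BDY})} One has $K_X^3\geq\frac1{420}$.
\item[(2)] {\rm (\cite{JLMS})} If $q(X)>0$, then $K_X^3\geq\frac1{22}$.
\end{itemize}
\end{thm}

We use the following standard facts about a pair $(X,\Delta)$, $\Delta\geq 0$, at nonsingular points of $X$ (see \cite{Ka97,Kol07}). If the pair is lc but not klt at $x$, there is a unique minimal lc center through $x$, and it is normal at $x$. If $Z$ is the minimal lc center at finitely many given points, an arbitrarily small perturbation of $\Delta$ is lc near them and has exactly one lc place there, with center $Z$ ({\it tie breaking}). When $K_X$ is ample, the perturbation can be made with divisors $\bQ$-linearly proportional to $K_X$. We also use inversion of adjunction \cite{Kawakita}.

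If $(X,\Delta)$ is lc at $x$, we write
$$b_x(\Delta)=\max\{c\geq 0\mid (X,\Delta,\mathfrak m_x^c)\text{ is lc at }x\}.$$
This is Helmke's local discrepancy \cite{Hel}. Blowing up $x$ shows that
\begin{equation}\label{bx} b_x(\Delta)\leq 3-\mult_x\Delta.\end{equation}

\begin{lem}\label{ext} Let $Y$ be a nonsingular projective 3-fold of general type and $S\subset Y$ a nonsingular surface of general type. Then $S$ is not contained in the augmented base locus ${\bf B}_+(K_Y+S)$. For $l$ sufficiently divisible, the map
$$H^0(Y,l(K_Y+S))\longrightarrow H^0(S,lK_S)$$
is surjective.
\end{lem}
\begin{proof} The $(K_Y+S)$-minimal model program does not contract $S$, since $S$ is not uniruled. On the minimal model, the log canonical divisor is big on the transform of $S$, by adjunction. So $S$ survives as a divisor $S'$ on the log canonical model $(Y',S')$, which is plt. This gives the first statement. Each $l$-canonical form on $S$ is a section of $l(K_{Y'}+S')|_{S'}=l(K_{S'}+{\rm Diff})$, and it extends to $Y'$ by Serre vanishing.
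\end{proof}

\subsection{Technical set up}\label{setup} Let $X$ be a normal projective 3-fold and $\Delta\geq0$ a $\bQ$-divisor, with $K_X$ and $\Delta$ both $\bQ$-Cartier. Let $C\not\subset{\rm Sing}(X)$ be an irreducible curve of genus $g$, with normalization $\nu:\tilde C\to C$. Assume that, at the generic point of $C$, the pair $(X,\Delta)$ is lc and has exactly one lc place $E$, with center $C$.

Choose the divisor $K_X$ so that its support does not contain $C$, and write $\nu^*K_X=\sum\kappa_qq$. On a log resolution $\pi:Y\to X$, write
$$K_Y+E+B=\pi^*(K_X+\Delta).$$
For every integer $m$, relative Kawamata--Viehweg vanishing gives a surjection
\begin{equation}\label{surj}
\pi_*\OO_Y(\roundup{m\pi^*K_X-B})\longrightarrow \pi_*\OO_E(\roundup{m\pi^*K_X-B}|_E).
\end{equation}
The left side is a subsheaf of $\OO_X(mK_X)$. So the right side has rank one on $C$, and the induced map $f:E\to\tilde C$ has connected fibers. Put
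$$\caG_m=f_*\OO_E(\roundup{m\pi^*K_X-B}|_E).$$
For $q\in\tilde C$, let $1-\phi_q$ be the lc threshold of $f^*q$ over $q$ with respect to $(E,B|_E)$. Let $t$ be a local parameter at $q$. Comparing coefficients along the components of $f^*q$, we get
\begin{equation}\label{te} t^e\in(\caG_m)_q\iff e>\phi_q-1-m\kappa_q.\end{equation}
The moduli part in the canonical bundle formula for $f$ has nonnegative degree (\cite{Ka98}, \cite[Section 8.3]{Kol07}). In other words,
\begin{equation}\label{sub} ((K_X+\Delta)\cdot C)\geq 2g-2+\sum_q\phi_q.\end{equation}

\begin{lem}\label{phi} Keep the above notation.
\begin{itemize}
\item[(1)] One has $\phi_q\geq\{m\kappa_q\}\geq 0$ for all $q$ and all integers $m$.
\item[(2)] Let $p$ be a nonsingular point of both $X$ and $C$, and let $x\in\OO_{X,p}$ restrict to a local parameter of $C$. Let $v$ be a divisorial valuation centered at $p$, scaled so that $v(x)=1$, and let $A$ be its log discrepancy for $(X,\Delta)$. Assume either that $A\geq0$, or that $v(h)\leq\ord_p(h|_C)$ for all $h\in\OO_{X,p}$. Then $\phi_p\geq 1-A$.
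\item[(3)] If $(X,\Delta)$ is lc at such a point $p$, then $\phi_p\geq 1-b_p(\Delta)$.
\end{itemize}
\end{lem}
\begin{proof} (1) By \eqref{surj}, a local section of $\caG_m$ is the restriction of a rational function $h$ with $\dv(h)+mK_X\geq0$ near $\nu(q)$. Its order at $q$ is therefore at least $-m\kappa_q$. So \eqref{te} fails for $e=-\rounddown{m\kappa_q}-1$, which is the assertion.

(2) Choose an integer $e\geq 0$ with $c=e+A\geq0$, taking $e=0$ if $A\geq0$. Near $p$, replace $\Delta$ by $\Delta+c\dv(x)$. This replaces $\phi_p$ by $\phi_p+c$, and $A$ by $-e$. We may assume that $v$ is given by a divisor on $Y$. For the new pair, each germ $h$ of $\pi_*\OO_Y(\roundup{-B})$ at $p$ satisfies $v(h)>e$. Under either assumption it follows that $\ord_p(h|_C)>e$. Now \eqref{surj} and \eqref{te}, with $m=0$, give $e\leq\phi_p+c-1$.

(3) Apply (2) to a valuation computing $b_p(\Delta)$, with $x$ a general element of $\mathfrak m_p$.
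\end{proof}

Let $p$ be a nonsingular point of both $X$ and $C$. A valuation {\it of type $(a,b)$ at $p$} is a monomial valuation with positive rational weights $(1,a,b)$ in local coordinates $(x,y,z)$ such that $C=\{y=z=0\}$. It satisfies $v(h)\leq\ord_p(h|_C)$, and its log discrepancy is $1+a+b-v(\Delta)$.

\begin{prop}\label{key} Let $X$ be a minimal 3-fold and $C$ an irreducible curve of genus $g$. Let $r$ be the denominator of $\xi=(K_X\cdot C)$. Let $\Delta\geq 0$ be a $\bQ$-divisor such that $(X,\Delta)$ is lc at the generic point of $C$ and $C$ is an lc center. Let $v_i$ be valuations of type $(a_i,b_i)$ at finitely many distinct points $p_i$. Then
$$(\Delta\cdot C)\geq 2g-1-\frac1r-\xi+\sum_i\big(v_i(\Delta)-a_i-b_i\big).$$
\end{prop}
\begin{proof} By tie breaking and continuity, we may assume that we are in the situation of \ref{setup}. Pick $m$ with $\{m\xi\}=1-\frac1r$. The number $\kappa_q$ is an integer if $\nu(q)\in X_{\rm reg}$. So Lemma \ref{phi}(1) gives
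$$\sum_{\nu(q)\in{\rm Sing}(X)}\phi_q\geq\sum_q\{m\kappa_q\}\geq\{m\xi\}=1-\frac1r.$$
By Lemma \ref{phi}(2), $\phi_{p_i}\geq v_i(\Delta)-a_i-b_i$. The other $\phi_q$ are nonnegative. Now use \eqref{sub}.
\end{proof}

\section{\bf Proof of the main theorem}

In this section $X$ is a minimal 3-fold of general type and $V=K_X^3$.

\subsection{Degrees of surfaces} The next lemma is an analogue, for an arbitrary surface of general type, of the estimates for pluricanonical pencils in \cite[3.4]{EXPIII}.

\begin{lem}\label{surf} Let $S\subset X$ be an irreducible surface of general type with $d=(K_X^2\cdot S)<1$. Then
$$V\leq\frac{d^{3/2}}{1-\sqrt d}.$$
Consequently $(K_X^2\cdot S)>7.84^{-2}$ for every irreducible surface $S$ meeting $U_X$.
\end{lem}
\begin{proof} Take a resolution $Y$ of $X$ on which the strict transform, again called $S$, is nonsingular. Since $S$ is not contracted to the canonical model, we have $S\not\subset{\bf B}_+(K_Y)$ and $\vol_{Y|S}(K_Y)=d$. Let $u_0$ be the supremum of those $u$ for which $K_Y-uS$ is big. By \cite[Corollary 4.25]{LM},
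$$V=3\int_0^{u_0}\vol_{Y|S}(K_Y-uS)\,du.$$
The function $\vol_{Y|S}^{1/2}$ is superadditive on classes whose augmented base locus does not contain $S$ (\cite[Theorem A]{ELMNP}). Lemma \ref{ext} gives $\vol_{Y|S}(K_Y+S)\geq\vol(K_S)\geq1$. From $(1+u)K_Y=(K_Y-uS)+u(K_Y+S)$ we obtain
$$\vol_{Y|S}(K_Y-uS)^{1/2}\leq\sqrt d-u(1-\sqrt d)$$
for $0\leq u<u_0$. Integration gives the inequality. The last statement follows from Theorem \ref{vol}(1), since $7.84^2\cdot 6.84>420$.
\end{proof}

\subsection{Degrees of curves}

\begin{thm}\label{curve} Let $k\geq5$ be an integer. If an irreducible curve $C$ meeting $U_X$ satisfies $(K_X\cdot C)<\frac1k$, then
$$V<V_k:=\frac4{3k^2(3k-2)}.$$
In particular, $\xi(X)\geq\frac16$.
\end{thm}
\begin{proof} The last statement follows from the first, since $V_6=\frac1{432}$.

Suppose that $V\geq V_k$. The curve $C$ has genus at least $2$, every surface containing it is of general type, and $\xi=(K_X\cdot C)>0$. Set
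$$\sigma=1+\frac{(k-1)\xi}2.$$
Then $\sigma>1$ and $\sigma+\xi<2$. The expression $\xi^3/(\sigma^2-\xi^2/4)$ increases with $\xi$ and equals $V_k$ at $\xi=\frac1k$. Hence
\begin{equation}\label{big}\frac{\xi^3}{\sigma^2}<\frac{\xi^3}{\sigma^2-\xi^2/4}<V_k\leq V.\end{equation}
The denominator $r$ of $\xi$ satisfies $\frac1r\leq1-k\xi$. So, for $\Delta$ and $v_i$ as in Proposition \ref{key},
\begin{equation}\label{K}(\Delta\cdot C)\geq2\sigma+\sum_i\big(v_i(\Delta)-a_i-b_i\big).\end{equation}

Fix \'etale coordinates $(x,y,z)$ on an open subset of $X_{\rm reg}$ which meets $C$ in the nonempty set $C^\circ=\{y=z=0\}$. For $p\in C^\circ$, let $v_p$ be the valuation of type $(\sigma,\sigma)$ in the coordinates $(x-x(p),y,z)$. By \ref{conv}(3) and \eqref{big}, there is an effective $D\sim_\bQ K_X$ with $v_p(D)>\xi=(D\cdot C)$. So some prime component $S_p$ of $D$ satisfies
\begin{equation}\label{exc}v_p(S_p)>(S_p\cdot C).\end{equation}
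When $q(X)>0$ we have $V\geq\frac1{22}>8V_k$, and in the same way we can choose $S_p$ with
\begin{equation}\label{exc2}v_p(S_p)>2(S_p\cdot C).\end{equation}
Note that \eqref{exc2} implies \eqref{exc}.

The surface $S_p$ contains $C$, since otherwise $v_p(S_p)\leq\ord_p(S_p|_C)\leq(S_p\cdot C)$. It is nonsingular at the generic point of $C$. Otherwise $C$ would be an lc center of $\lambda S_p$, where $\lambda$ is the lc threshold at that point, and \eqref{K} for $\lambda S_p$ and $v_p$ would contradict \eqref{exc}.

We shall use the following observation several times. Let $S\supset C$ be a prime divisor which is nonsingular at the generic point of $C$. Let $G\geq0$ be a $\bQ$-divisor not containing $S$, such that $G|_S$ has multiplicity $s>0$ along $C$. Then \eqref{K} applies to $\Delta=S+\frac1sG$, by inversion of adjunction.
\medskip

{\bf Case 1}. For some $p$, the surface $S=S_p$ is nonsingular at $p$.

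Then $v_p(S)=\sigma$. Put $n_1=(S\cdot C)<\sigma$ and $n_2=2\sigma-n_1>\sigma$. Fix a general point $p'\in C$, and new coordinates $(x,y,z)$ at $p'$ with $S=\{y=0\}$ and $C=\{y=z=0\}$. For an effective $\bQ$-divisor $G$ on $X$, write
$$G=uS+G',\qquad G'|_S=sC+G''\ \text{near }p',\qquad \ell=(G''\cdot C)_{p'},$$
where $G'$ does not contain $S$ and $G''$ does not contain $C$. We claim that
\begin{equation}\label{bez}(G\cdot C)\geq n_1u+n_2s+\ell.\end{equation}
This is clear if $s=0$. If $s>0$, take the valuation of type $(a,b)$ at $p'$ with $a\gg b\gg1$. Its value on $G'$ is $bs+\ell$. Then \eqref{K} for $S+\frac1sG'$ reads $n_1+\frac1s(G'\cdot C)\geq2\sigma+\frac\ell s$, which gives \eqref{bez}.

Let $S_0$ be the minimal model of $S$, and $C_0$ the image of $C$ in $S_0$. We may identify $S$ and $S_0$ near $p'$. By Lemma \ref{ext}, each effective $\bQ$-divisor $H_0\sim_\bQ K_{S_0}$ is, near $p'$, the restriction of an effective $H\sim_\bQ K_X+S$ not containing $S$. So the numbers $s$ and $\ell$ of $H_0$ satisfy
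\begin{equation}\label{H}\xi+n_1\geq n_2s+\ell.\end{equation}
The curve $C_0$ is not contracted to the canonical model of $S_0$. By Serre vanishing on that model, we can choose $H_0$ with $s=0$ and with $\ell$ arbitrarily close to $(K_{S_0}\cdot C_0)$. Since $\xi+n_1<2$, we get $(K_{S_0}\cdot C_0)=1$. Then $C_0^2\geq1$ by adjunction, and $C_0\equiv K_{S_0}$ by the Hodge index theorem. So $K_{S_0}-sC_0$ is big for all $s<1$, and \eqref{H} yields $\xi+n_1\geq n_2$. Therefore
$$\sigma-\frac\xi2\leq n_1<\sigma,\qquad n_1n_2\geq\sigma^2-\frac{\xi^2}4.$$

Let $w$ be the valuation of type $(n_1,n_2)$ at $p'$. When $G$ is integral, the monomial $x^\ell y^uz^s$ occurs in its local equation. Hence \eqref{bez} gives $w(G)\leq(G\cdot C)$ for all effective $G$. By \ref{conv}(3), we have $n_1n_2V\leq\xi^3$. This contradicts \eqref{big}.
\medskip

{\bf Case 2}. For every $p\in C^\circ$, the surface $S_p$ is singular at $p$.

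The Chow variety has countably many components, and there are countably many possible values of $v_p(S_p)$. So we may take the $S_p$ in an algebraic family, parametrized by a curve \'etale over $C^\circ$, in which
$$\mu=v_p(S_p)\quad\text{and}\quad e=(S_p\cdot C)$$
are constant. The family is nonconstant, since each member has only finitely many singular points on $C$. We have $\mu>e$ and $\mu\geq\min\{\sigma+1,2\sigma\}>2$.

Use $t=x(p)$ as a local parameter of the family. Differentiating a series $\sum a_{lij}(t)(x-t)^ly^iz^j$ with respect to $t$ preserves its vanishing on $C$, and lowers $v_p$ by at most one.
\medskip

{\bf Subcase (2-1)}. Assume $q(X)=0$. The $S_p$ are then linearly equivalent. Write $S_p=\dv(F_p)$, where $F_p$ varies algebraically in a fixed space of sections. We first show that a general $S_p$ is singular at a second point $o\in C^\circ$.

Let $p,p'$ be general. If $S_p$ and $S_{p'}$ were transversal at the generic point of $C$, then \eqref{K} for $S_p+S_{p'}$, with $v_p$ and $v_{p'}$, would give
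$$2e\geq2\sigma+2(\mu+\sigma-2\sigma)=2\mu,$$
which is false. So the $S_p$ are tangent to each other along $C$. Fix a general $p_0$. The ratios $h_p=dF_p/dF_{p_0}$ along $C$ form an algebraic family of nonzero rational functions on $\tilde C$. At the finitely many points of $\tilde C\setminus C^\circ$, the order of $h_p$ is the same for all general $p$. If $p$ were the only singular point of $S_p$ on $C^\circ$, we would have $\dv(h_p/h_{p'})=j(p-p')$ for a fixed $j\geq1$ and general $p,p'$. This is impossible on a curve of positive genus. So $o$ exists.

For general $p$, put $S'=\dv(\partial F_p/\partial t)$. This divisor is linearly equivalent to $S_p$ and different from it, so it does not contain $S_p$. It contains $C$, and $v_p(S')\geq\mu-1$. Let $s>0$ be the multiplicity of $S'|_{S_p}$ along $C$. Apply \eqref{K} to $S_p+\frac1sS'$, with $v_p$ and with $\mult_o$, which has type $(1,1)$. We get
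$$\Big(1+\frac1s\Big)e\geq2\sigma+\Big(\mu+\frac{\mu-1}s-2\sigma\Big)+\Big(2+\frac1s-2\Big)=\Big(1+\frac1s\Big)\mu,$$
a contradiction.
\medskip

{\bf Subcase (2-2)}. Assume $q(X)>0$. Fix an ample divisor $A$ all of whose twists by ${\rm Pic}^0(X)$ are very ample. Let $N$ be sufficiently divisible. After shrinking the parameter curve, we can choose an algebraic family of effective divisors $A_p\equiv A$, not containing $S_p$, such that $NS_p+A_p=\dv(F_p)$ moves in a fixed linear system. For general $p$, put
$$S'=\frac1N\dv(\partial^NF_p/\partial t^N).$$
Locally $F_p=f^Na$, where $f$ defines $S_p$. On $S_p$ the $N$-th derivative equals $N!\,(\partial f/\partial t)^Na$, which is nonzero. So $S'$ does not contain $S_p$. It contains $C$, and $v_p(S')\geq\mu-1$. With $s$ as before, \eqref{K} gives
$$e+\frac1s\Big(e+\frac{(A\cdot C)}N\Big)\geq\mu+\frac{\mu-1}s.$$
As $e<\mu$, this implies $e+\frac1N(A\cdot C)>\mu-1$. Letting $N$ tend to infinity, we get $e\geq\mu-1>\frac\mu2$. This contradicts \eqref{exc2}.
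\end{proof}

\subsection{A sufficient condition for separating points} Until the end of \ref{two} we replace $X$ by its canonical model, as \ref{conv}(2) allows. Thus $K_X$ is ample. Fix $n\geq2$ and positive numbers $\beta,\gamma$ such that
$$\beta^2(K_X^2\cdot S)\geq n,\qquad\gamma(K_X\cdot C)\geq n$$
for all irreducible surfaces $S$ and curves $C$ meeting $U_X$.

Let $\Sigma\subset U_X$ be a nonempty set of at most $n$ points. Call an integer $m$ {\it good for $\Sigma$} if some section of $mK_X$ is nonzero at exactly one point of $\Sigma$. If $m$ is good for all such sets, then $|mK_X|$ separates all of them, by induction on the number of points.

\begin{prop}\label{cut} Let $D\sim_\bQ\alpha K_X$ be effective, with $\mult_xD\geq1$ for all $x\in\Sigma$. Then there are $b\in[0,2]$, $\theta\in[0,1]$ and an integer $j\in[0,n]$ such that $m$ is good for $\Sigma$ whenever
$$m-1>T:=(3-b)\alpha+\theta\rho+\gamma\min\{1,(1-\theta)b\},$$
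where
$$\rho=\beta\sqrt{\frac{(n-j)b^2+2j\min\{b,1\}^2}n}.$$
If $j>0$, then some component of $D$ with coefficient at least $\frac13$ has multiplicity $2$ at $j$ points of $\Sigma$.
\end{prop}
\begin{proof} We omit from the notation errors which can be made arbitrarily small. Consider effective divisors $\Delta\sim_\bQ\tau K_X$ such that $(X,\Delta)$ is klt at no point of $\Sigma$ and is lc at some point of $\Sigma$.

We {\it prepare} such a $\Delta$ as follows. For each $x\in\Sigma$ where the pair is lc, let $Z_x$ be the minimal lc center through $x$. Choose $Z$ maximal among the $Z_x$, and put $\Sigma_Z=\{x\mid Z_x=Z\}$. If $Z_y\neq Z$, then $Z_y$ misses $\Sigma_Z$, since otherwise it would contain $Z$. Add a small multiple of a divisor which contains all such $Z_y$ and misses $\Sigma_Z$. The pair is now not lc at any point of $\Sigma\setminus\Sigma_Z$. This persists when we apply tie breaking to $Z$ at the points of $\Sigma_Z$. These changes increase $\tau$, and the numbers $b_x(\Delta)$ for $x\in\Sigma_Z$, arbitrarily little.

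Let $\lambda\leq3$ be the largest of the lc thresholds of $D$ at the points of $\Sigma$. Put $\Delta=\lambda D$ and $b=\min\{2,3-\lambda\}$. Then $\tau\leq(3-b)\alpha$. A non-klt point has multiplicity at least one, so \eqref{bx} gives $b_x(\Delta)\leq b$ at the lc points of $\Sigma$. Prepare $\Delta$.

Suppose that $Z$ is a surface. By \eqref{bx}, it has multiplicity at most $2$ at each $x\in\Sigma_Z$, because $b_x(\Delta)>0$. Let $j$ be the number of its double points in $\Sigma_Z$. Put $c_x=\min\{b,1\}$ at these points, and $c_x=b$ at the other points of $\Sigma_Z$. Then $b_x(\Delta)\leq c_x$ by \eqref{bx}, and
$$\rho^2(K_X^2\cdot Z)\geq\sum_{x\in\Sigma_Z}c_x^2\mult_xZ.$$
A dimension count on $Z$ and Serre vanishing give an effective $D'\sim_\bQ\rho K_X$, not containing $Z$, such that $D'|_Z$ has $\mathfrak m_{Z,x}$-adic order at least $c_x$ at each $x\in\Sigma_Z$. By inversion of adjunction,
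$$b_x(\Delta+\theta D')\leq b_x(\Delta)-\theta c_x\leq(1-\theta)c_x$$
as long as the new pair is lc at $x$. Let $\theta\leq1$ be the largest of the lc thresholds of $D'$ with respect to $(X,\Delta)$ at the points of $\Sigma_Z$. Replace $\Delta$ by $\Delta+\theta D'$ and prepare it. The new center $Z$ has dimension at most one. If this was so from the start, put $\theta=0$ and $j=0$. In both cases
$$\tau\leq(3-b)\alpha+\theta\rho,\qquad b_x(\Delta)\leq(1-\theta)b\quad(x\in\Sigma_Z).$$

Suppose that $Z$ is a curve. It is nonsingular at the points of $\Sigma_Z$, and we are in the situation of \ref{setup}. Put $c=\min\{1,(1-\theta)b\}$. Lemma \ref{phi} gives $1-\phi_x\leq c$ for $x\in\Sigma_Z$. Choose an effective $D''\sim_\bQ c\gamma K_X$, not containing $Z$, such that $D''|_Z$ has order at least $c$ at these points. By the definition of $\phi_x$, some divisor centered at $x$ has log discrepancy at most $0$ for $\Delta+D''$. So the lc thresholds of $D''$ with respect to $(X,\Delta)$ at the points of $\Sigma_Z$ are at most $1$. Add $D''$ to $\Delta$ with the largest of them as coefficient, and prepare the result. The new center is a point.

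We end with $\Delta\sim_\bQ\tau K_X$, $\tau\leq T<m-1$, whose non-klt locus contains $\Sigma$ and has some $x\in\Sigma$ as an isolated point. Nadel vanishing on a resolution of $X$ gives a section of $mK_X$ which is nonzero at $x$ and vanishes on $\Sigma\setminus\{x\}$.
\end{proof}

\begin{lem}\label{num} Assume that $\alpha\leq0.9\beta$ and $\beta\leq\gamma$. Then
$$T\leq\max\Big\{\alpha+\beta+\gamma,\ 2\alpha+\beta\sqrt{1+j/n}\Big\}.$$
\end{lem}
\begin{proof} Since $T$ is piecewise linear in $\theta$, it is enough to consider $\theta=0$, $\theta=1$ and, when $b\geq1$, $\theta=1-\frac1b$.

For $\theta=0$ we have $T\leq2\alpha+\gamma$. For $\theta=1$, the function $T$ is convex in $b$ on $[0,1]$ and on $[1,2]$. Its values at $b=0,1,2$ are at most $3\alpha$, $2\alpha+\beta\sqrt{1+j/n}$ and $\alpha+2\beta$ respectively.

For $\theta=1-\frac1b$, we use $\rho\leq\beta\max\{b,\sqrt2\}$ to get
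$$\frac{T-\alpha-\gamma}\beta\leq0.9(2-b)+\Big(1-\frac1b\Big)\max\{b,\sqrt2\}.$$
If $b\geq\sqrt2$, the right side is at most $1$. Otherwise it is at most $1.8+\sqrt2-2\sqrt{0.9\sqrt2}<1$, by the inequality of arithmetic and geometric means.
\end{proof}

A divisor $D$ as in Proposition \ref{cut} exists whenever $\alpha$ is rational and $\alpha^3V>n$. By Lemma \ref{surf} and Theorem \ref{curve}, we may take
$$\beta=7.84\sqrt n,\qquad\gamma=6n.$$
Then $\beta\leq\gamma$ for all $n\geq2$.

\subsection{Proof of Theorem \ref{main} when $n\geq3$}
\begin{proof} Since $7.49^3>420$, we may take $\alpha\leq7.49\sqrt[3]n$. Then $\alpha\leq0.9\beta$ and, as $n\geq3$, also $\alpha+(\sqrt2-1)\beta\leq\gamma$. Lemma \ref{num} gives
$$T\leq6n+7.84\sqrt n+7.49\sqrt[3]n.$$
Since $0.16\sqrt n+0.51\sqrt[3]n>1$ for $n\geq3$, the hypothesis on $m$ implies $m-1>T$.
\end{proof}

\subsection{Proof of Theorem \ref{main} when $n=2$}\label{two}
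\begin{proof} Here $m\geq34$, so it suffices to find $D$ with $T<33$. We have $\beta<11.09$ and $\gamma=12$. Take $\alpha=9.6$. For $l$ large and divisible, let $\Lambda_l\subset|lK_X|$ be the system of divisors of multiplicity at least $l/\alpha$ at the points of $\Sigma$. Let $D$ be $\alpha/l$ times a general member. If $j\leq1$, then Lemma \ref{num} gives
$$T\leq\max\{32.69,\ 19.2+7.84\sqrt3\}<33.$$

Assume that $j=2$. We use a fixed component to improve the dimension count, as in \cite{Ka97}. By Bertini's theorem, $\Lambda_l$ has a fixed component of multiplicity at least $l/(3\alpha)$ which is double at both points of $\Sigma$. At each of these points, the leading forms of all members of $\Lambda_l$ are therefore divisible by a fixed form of degree at least $2l/(3\alpha)$. Put $\alpha'=8.65$. The number of conditions imposed on $|lK_X|$ by multiplicity $l/\alpha'$ at both points is then at most $cl^3/6+O(l^2)$, where
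$$c=\frac2{\alpha^3}+2\Big(\frac1{\alpha'}-\frac2{3\alpha}\Big)^3-2\Big(\frac1{3\alpha}\Big)^3<0.002374<\frac1{420}.$$
The error term does not depend on the fixed component. So, $l$ being large, we can apply Proposition \ref{cut} afresh with $\alpha'$ in place of $\alpha$. Whatever the new value of $j$ is, Lemma \ref{num} gives
$$T\leq\max\{31.74,\ 17.3+15.68\}<33.\qedhere$$
\end{proof}

Corollary \ref{cc} consists of the cases $n=2$ and $n=4$ of Theorem \ref{main}. Injectivity on $U_X$ implies birationality by \ref{conv}(1).

\begin{rem}\label{without} In place of \cite{BDY} one may use the bound $V\geq\frac1{1680}$ of \cite[Theorem 1.6]{EXPIII}. Then Theorem \ref{curve} gives $\xi(X)\geq\frac1{10}$, and Lemma \ref{surf} gives $(K_X^2\cdot S)>12.24^{-2}$. For $n=2$ we can take $\alpha=15$, $\beta=12.24\sqrt2$ and $\gamma=20$, so that $T<55$. This already shows that $\varphi_m$ is injective on $U_X$ for all $m\geq56$.
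\end{rem}

\subsection{Proof of Theorem \ref{slope}}
\begin{proof} Theorem \ref{curve} gives $\xi(X)\geq\frac16$. Apply Proposition \ref{cut} with $\alpha\leq\beta=7.84\sqrt n$ and $\gamma=n/\xi(X)$. Since $\rho\leq\beta\max\{b,\sqrt2\min\{b,1\}\}$, we get
$$T\leq(2+\sqrt2)\beta+\gamma\leq27\sqrt n+\frac n{\xi(X)}.$$
This gives the upper bound.

Let $C$ be an irreducible curve meeting $U_X$. By \ref{conv}(1), the set $C\cap U_X$ is infinite. If $|mK_X|$ separates $n$ of its points, then it cuts out on $\tilde C$ a linear series of dimension at least $n-1$, whose moving part has degree at most $m(K_X\cdot C)$. Since $\tilde C$ is not rational, $m(K_X\cdot C)\geq n$. This gives the lower bound.

A general $X_{46}$ is a double cover of $\bP=\bP(4,5,6,7)$, and its canonical class is the pull-back of $\OO_\bP(1)$. The closures of the curves
$$t\longmapsto(c_1t^2:c_2t^2:c_3t^3:c_4t^3),\qquad c_i\in\bC^*,$$
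cover a dense open subset of $\bP$. The degree of $\OO_\bP(1)$ on such a parametrized curve is the difference between the largest and the smallest of $\frac24,\frac25,\frac36,\frac37$, which is $\frac1{10}$. Hence a curve of canonical degree at most $\frac15$ passes through a very general point of $X_{46}$. So $\xi(X_{46})\leq\frac15$ and $r_s(X_{46};n)\geq5n$.
\end{proof}

\subsection{Open question} Does every minimal 3-fold of general type satisfy $\xi(X)\geq\frac15$? By Theorem \ref{curve}, this holds when $K_X^3\geq\frac4{975}$. By Theorem \ref{slope}, a positive answer would give $\sup_Xr_s(X;n)=5n+O(\sqrt n)$.

\begin{thebibliography}{99}
\bibitem{AS} U. Angehrn, Y.-T. Siu, {\it Effective freeness and point separation for adjoint bundles}, Invent. Math. {\bf 122} (1995), 291--308.
\bibitem{BDY} P. Bie, P. Du, Z. Yu, {\it The minimum canonical volume of threefolds of general type}, arXiv:2611.12786.
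\bibitem{JLMS} J. A. Chen, M. Chen, {\it The canonical volume of 3-folds of general type with $\chi\leq0$}, J. London Math. Soc. {\bf 78} (2008), 693--706.
\bibitem{EXPIII} J. A. Chen, M. Chen, {\it Explicit birational geometry of 3-folds and 4-folds of general type, III}, Compos. Math. {\bf 151} (2015), 1041--1082.
\bibitem{Chen18} M. Chen, {\it On minimal 3-folds of general type with maximal pluricanonical section index}, Asian J. Math. {\bf 22} (2018), 257--268.
\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, {\it Local positivity of ample line bundles}, J. Differential Geom. {\bf 42} (1995), 193--219.
\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye, M. Popa, {\it Restricted volumes and base loci of linear series}, Amer. J. Math. {\bf 131} (2009), 607--651.
\bibitem{HM} C. D. Hacon, J. McKernan, {\it Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. {\bf 166} (2006), 1--25.
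\bibitem{Hel} S. Helmke, {\it On Fujita's conjecture}, Duke Math. J. {\bf 88} (1997), 201--216.
\bibitem{IF} A. R. Iano-Fletcher, {\it Working with weighted complete intersections}, in: Explicit birational geometry of 3-folds, Cambridge Univ. Press, 2000, 101--173.
\bibitem{Kawakita} M. Kawakita, {\it Inversion of adjunction on log canonicity}, Invent. Math. {\bf 167} (2007), 129--133.
\bibitem{Ka91} Y. Kawamata, {\it On the length of an extremal rational curve}, Invent. Math. {\bf 105} (1991), 609--611.
\bibitem{Ka97} Y. Kawamata, {\it On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. {\bf 308} (1997), 491--505.
\bibitem{Ka98} Y. Kawamata, {\it Subadjunction of log canonical divisors, II}, Amer. J. Math. {\bf 120} (1998), 893--899.
\bibitem{Kol07} J. Koll\'ar, {\it Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.
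\bibitem{LM} R. Lazarsfeld, M. Musta\c t\u a, {\it Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 783--835.
\bibitem{Tak06} S. Takayama, {\it Pluricanonical systems on algebraic varieties of general type}, Invent. Math. {\bf 165} (2006), 551--587.
\bibitem{Tak07} S. Takayama, {\it On the invariance and the lower semi-continuity of plurigenera of algebraic varieties}, J. Algebraic Geom. {\bf 16} (2007), 1--18.
\bibitem{Tod} G. T. Todorov, {\it Pluricanonical maps for threefolds of general type}, Ann. Inst. Fourier {\bf 57} (2007), 1315--1330.
\bibitem{Zhang} T. Zhang, {\it On generic finiteness of pluricanonical maps of threefolds of general type}, arXiv:2607.02066.
\end{thebibliography}

\end{document}
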